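\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Closed geodesics and Ricci curvature]{Closed geodesics, filling of loops, and lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the length of a shortest closed geodesic on a closed Riemannian manifold by a multiple of the diameter. The factor depends only on the dimension, on a lower bound for the Ricci curvature and, logarithmically, on the volume. We also prove a uniform isoperimetric inequality for discs spanning null-homotopic loops in noncollapsed manifolds with a lower Ricci curvature bound. Both results rest on a Bishop--Gromov inequality for geodesics which cannot be shortened without first being lengthened by a prescribed amount.
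\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$. We write $\ell(M)$ for \textit{the length of a shortest nonconstant periodic geodesic}, and put
\[v(M):=\frac{\vol M}{(\diam M)^n}.\]
Let $\gamma$ be a null-homotopic Lipschitz loop in $M$, of length $|\gamma|$. We define \textit{the height of $\gamma$} by
\[\hgt(\gamma):=\inf_{\{\gamma_t\}}\,\sup_t|\gamma_t|,\]
where $\{\gamma_t\}$ ranges over the null-homotopies of $\gamma$ which fix the base point. \textit{The filling area} $A(\gamma)$ is the infimum of the areas of the Lipschitz discs spanning $\gamma$.

Gromov \cite{G83} asked whether $\ell(M)$ is bounded in terms of the volume, and the same question for the diameter is equally classical. If $M$ is not simply connected, then $\ell(M)\le2\diam M$. Croke \cite{Cr} answered both questions for the $2$-sphere. We study the problem in all dimensions under the scale invariant hypothesis
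\begin{equation}\label{ric}
(\diam M)^2\Ric_M\ge-K(n-1),\qquad K\ge0.
\end{equation}
Our main theorem is:

\begin{theorem}\label{main}
If $M$ satisfies \eqref{ric}, then
\[\ell(M)\le C(n,K)\,\log\Big(2+\frac1{v(M)}\Big)\diam M.\]
In particular, $\ell(M)$ is bounded in terms of the dimension, a lower bound for the Ricci curvature, an upper bound for the diameter and a lower bound for the volume.
\end{theorem}

To our knowledge, the last assertion was open. The closest earlier results are these:
\begin{enumerate}
\item Nabutovsky--Rotman \cite{NR03} proved it with a lower bound for the \textit{sectional} curvature. Their bound grows exponentially in a power of the inverse volume.
\item Wu--Zhu \cite{WZ1} proved it for $n=4$ with a \textit{two-sided} bound for the Ricci curvature.
\item Rotman \cite{Ro} proved $\ell(M)\le8\pi n$ if $\Ric_M\ge n-1$. This needs no volume bound, but it needs positive curvature.
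\end{enumerate}

The second theorem controls the filling of loops, whether or not short closed geodesics exist.

\begin{theorem}\label{fill}
Assume \eqref{ric} and $v(M)\ge v>0$. Let $\gamma$ be a null-homotopic loop with $|\gamma|\le L\diam M$. Then, with $C=C(n,K,v,L)$,
\begin{enumerate}
\item $\hgt(\gamma)\le C\diam M$,
\item $A(\gamma)\le C\hgt(\gamma)^2$.
\end{enumerate}
\end{theorem}

Two applications are a linear length bound for families of loops (Corollary \ref{families}) and a linear bound for integral homological fillings of loops (Corollary \ref{homology}). Estimates of the first kind were known under a lower sectional curvature bound \cite{BCRS}, and of the second kind in dimension four under a two-sided Ricci bound \cite{WZ2}. Filling areas of this type are the input for the estimates of minimal surfaces in \cite{NR06}. See \cite{PW} for qualitative results on contracting loops in noncollapsed limit spaces.

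Our estimates resemble those of Honda \cite{Ho}. He places the first eigenvalue in the family $(\lambda_{1,p})^{1/p}$, whose ends $p=1$ and $p=\infty$ are an isoperimetric and a metric invariant. He controls this family uniformly in the parameter and in the space, and obtains by compactness scale invariant comparisons with the diameter under \eqref{ric}. We work with loops rather than functions; no result on the $p$-Laplacian is needed. Our isoperimetric and metric invariants are $A$ and $\hgt$. The proofs use a barrier $S>0$: we consider geodesics which cannot be shortened without first being lengthened by $S$. As $S\to\infty$, these reduce to the projections of minimal geodesics of the universal cover. There are three steps:
\begin{enumerate}
\item We prove a Bishop--Gromov inequality for such geodesics, uniformly in $S$. The associated volume drops when $S$ passes the heights of short loops (Proposition \ref{drop}).
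\item In the absence of short closed geodesics, these heights have no large gaps. Hence they are bounded, and Theorem \ref{main} follows by a min-max argument.
\item Compactness gives Theorem \ref{fill}. For the height we use the finiteness of a set of group presentations. For the area we use that at most scales $M$ is Gromov--Hausdorff close to a cone.
\end{enumerate}

Section 2 contains the notation and the first step. In Section 3 we prove Theorem \ref{main} and (1) of Theorem \ref{fill}. Section 4 is devoted to the isoperimetric inequality.

\section{Preliminaries}

\subsection{Notation}
Both theorems are scale invariant, so we assume $\diam M=1$ and $\Ric_M\ge-K(n-1)$. Let $V(R)$ be the volume of an $R$-ball in the simply connected $n$-dimensional space of curvature $-K$. The symbol $\Psi$ denotes quantities which tend to $0$ with a parameter $\delta$, uniformly in $M$, when all other parameters are fixed.

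Paths are Lipschitz maps $[0,1]\to M$, and families of paths are continuous in the uniform topology. We write $\alpha\beta$ for the concatenation and $\bar\alpha$ for the reversed path. A geodesic is \textit{stable} if no interior point is conjugate to its initial point. For $w\in T_xM$ we put $\gamma_w(t):=\exp_x(tw)$, and $J(w)$ is the absolute Jacobian of $\exp_x$ at $w$.

\subsection{Homotopies of bounded length}
We write $\alpha\sim_L\beta$ if $\alpha$ and $\beta$ are homotopic with fixed endpoints through paths whose lengths have supremum less than $L$. This is an equivalence relation on paths of length less than $L$, and it does not see reparametrizations.

\begin{lemma}\label{elem}
\begin{enumerate}
\item If $\alpha\sigma\sim_L\beta\sigma$, then $\alpha\sim_{L+|\sigma|}\beta$.
\item Let $\alpha,\beta$ be $\lambda$-Lipschitz and uniformly $\epsilon$-close, with $\epsilon$ less than the injectivity radius. Let $\tau_t$ be the minimal geodesic from $\alpha(t)$ to $\beta(t)$. Then $\alpha$ is homotopic to $\tau_0\beta\bar\tau_1$ through paths of length at most $\lambda+2\epsilon$, continuously in $\alpha$.
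\item A compact family of paths of length at most $\lambda$ can be deformed to a family of $\lambda$-Lipschitz paths, fixing endpoints and not increasing lengths. Members which are $\lambda$-Lipschitz remain so during the deformation.
\item Every nonempty union of $\sim_L$-classes of paths from $x$ to $y$ contains a shortest path, and this is a stable geodesic.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), append $\bar\sigma$ and retract $\sigma\bar\sigma$. For (2), use the paths $\alpha|_{[0,t]}\,\tau_t\,\beta|_{[t,1]}\,\bar\tau_1$. For (3), take a fine subdivision, gradually replace its arcs by minimal geodesics, and then deform the parametrization linearly to constant speed.

For (4), a minimizing sequence of constant speed subconverges uniformly. By (2), the limit is $\sim_L$-equivalent to the late terms. It is a stable geodesic, since otherwise a small variation would shorten it.
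\end{proof}

Let $\alpha=\alpha_1\cdots\alpha_q$ and $\beta=\beta_1\cdots\beta_q$ be loops. An \textit{$L$-ladder} from $\alpha$ to $\beta$ consists of paths $\tau_0,\dots,\tau_q=\tau_0$ with $\alpha_k\sim_L\tau_{k-1}\beta_k\bar\tau_k$ for all $k$. Its \textit{cells} are the loops $c_k:=\alpha_k\tau_k\bar\beta_k\bar\tau_{k-1}$.

\begin{lemma}\label{ladder}
In this situation, if $\alpha$ is null-homotopic, then $\hgt(c_k)<2L$ and
\[A(\alpha)\le A(\beta)+\sum_kA(c_k),\qquad \hgt(\beta)\le\hgt(\alpha)+|\alpha|+|\beta|+5L.\]
\end{lemma}

\begin{proof}
The first assertion is immediate, and the second follows by gluing discs. For the third, pass successively through the loops $\tau_0\beta_1\cdots\beta_k\bar\tau_k\alpha_{k+1}\cdots\alpha_q$. This gives $\alpha\sim_{|\alpha|+|\beta|+3L}\tau_0\beta\bar\tau_0$. Conjugating by $\bar\tau_0$ costs at most $2L$.
\end{proof}

We also use the Birkhoff--Lyusternik--Fet deformation \cite{Kl}: \textit{if $\ell(M)>\lambda$, then every compact family of free loops of length at most $\lambda$ can be deformed to a family of constant loops, through loops of length at most $\lambda$.}

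\subsection{Volume comparison with a barrier}

\begin{definition}
Let $S>0$. A geodesic $\gamma$ is \textit{$S$-minimal} if it is a shortest path in its $\sim_{|\gamma|+S}$-class. We put
\[U_S:=\{w\in T_xM:\gamma_w\text{ is $S$-minimal}\},\qquad
\Theta_x(S,R):=\frac1{V(R)}\int_{U_S\cap\{|w|\le R\}}J(w)\,dw.\]
\end{definition}

The set $U_S$ is closed, by (2) of Lemma \ref{elem}. Let $N_x(y;S,R)$ be the number of $S$-minimal geodesics from $x$ to $y$ of length at most $R$. The area formula gives
\begin{equation}\label{areaf}
\int_MN_x(y;S,R)\,dy=V(R)\,\Theta_x(S,R).
\end{equation}
Counting geodesics in this way goes back to Berger--Bott \cite{BB}.

\begin{proposition}\label{BG}
\begin{enumerate}
\item $\Theta_x(S,R)$ is nonincreasing in $S$ and in $R$, and
\[\vol B_R(x)/V(R)\le\Theta_x(S,R)\le1.\]
\item Every path of length at most $R$ is $\sim_{R+S}$-equivalent to an $S$-minimal geodesic of length at most $R$.
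\item For almost every $y$, two distinct $S$-minimal geodesics from $x$ to $y$ are never $\sim_S$-equivalent.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An initial segment of an $S$-minimal geodesic is $S$-minimal, since a homotopy shortening the segment would shorten the whole geodesic. So $U_S$ is star-shaped. It decreases with $S$, it contains the minimal geodesics, and all its geodesics are stable. Along a stable geodesic, the quotient of $J$ by the Jacobian of the model space is nonincreasing and at most $1$, by Bishop's inequality. Integration in polar coordinates gives the assertions.

(2) Take a shortest path in the $\sim_{R+S}$-class.

(3) Let $w_1(y)\ne w_2(y)$ be two smooth local inverses of $\exp_x$. The gradient of $|w_i|^2/2$ is the terminal velocity of $\gamma_{w_i}$, and these two velocities differ. Hence $\{|w_1|=|w_2|\}$ is a null set. Countably many local inverses suffice, so Sard's theorem shows that for almost every $y$ distinct geodesics from $x$ to $y$ have distinct lengths. If two of them are $\sim_S$-equivalent, the longer one is not $S$-minimal.
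\end{proof}

The next statement is a version, with control of lengths, of Anderson's count of short elements of the fundamental group \cite{An}.

\begin{corollary}\label{count}
Let $R,\rho>0$. The paths from $x$ to $y$ of length at most $R$ lie in at most $V(R+\rho)/\vol B_\rho(y)$ classes of $\sim_{R+3\rho}$.
\end{corollary}

\begin{proof}
By \eqref{areaf}, there is $y'\in B_\rho(y)$ for which $N_x(y';\rho,R+\rho)$ is at most this number. Let $\sigma$ be a minimal geodesic from $y$ to $y'$. If $|\alpha|\le R$, then $\alpha\sigma$ is $\sim_{R+2\rho}$-equivalent to one of the geodesics counted. Now cancel $\sigma$.
\end{proof}

The following estimate is used in the proofs of both theorems.

\begin{proposition}\label{drop}
Let $k\ge2$, and let $\gamma_1,\dots,\gamma_k$ be null-homotopic loops at $x$ of length at most $r$, with strictly increasing heights. If
\[\hgt(\gamma_2)>S+2R+r\qquad\text{and}\qquad S'>\hgt(\gamma_k)+R,\]
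then
\[\Theta_x(S',R)\le\frac{V(R+r)}{k\,V(R)}\,\Theta_x(S,R).\]
\end{proposition}

\begin{proof}
Put $L:=S+R+r$, so that $L<S'$. Take $y$ as in (3) of Proposition \ref{BG}, and let $\alpha_1,\alpha_2,\dots$ be the $S'$-minimal geodesics from $x$ to $y$ of length at most $R$. We claim that the paths $\gamma_j\alpha_i$ are pairwise inequivalent for $\sim_L$.

Suppose that $\gamma_j\alpha_i\sim_L\gamma_{j'}\alpha_{i'}$ with $j\le j'$. Since $\gamma_j\alpha_i\sim_{S'}\alpha_i$ and $\gamma_{j'}\alpha_{i'}\sim_{S'}\alpha_{i'}$, we get $\alpha_i\sim_{S'}\alpha_{i'}$, so $i=i'$. Cancelling $\alpha_i$ gives $\gamma_j\sim_{L+R}\gamma_{j'}$. Therefore
\[\hgt(\gamma_{j'})\le\max\{L+R,\hgt(\gamma_j)\},\]
which forces $j=j'$.

By the claim and (2) of Proposition \ref{BG}, we have $N_x(y;S,R+r)\ge kN_x(y;S',R)$. Integrate in $y$, and use $\Theta_x(S,R+r)\le\Theta_x(S,R)$.
\end{proof}

\subsection{Almost conical scales}
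In this subsection we assume $\vol M\ge v$. Put $\vartheta_z(t):=\vol B_t(z)/V(t)$.

\begin{definition}
Let $0<\delta<1$. A point $z$ is \textit{$\delta$-conical at scale $r$} if $r\le\delta^2$,
\[\vartheta_z(\delta r)\le(1+\delta)\,\vartheta_z(r/\delta)\quad\text{and}\quad
\Theta_z(\delta r,\delta r)\le(1+\delta)\,\Theta_z(r/\delta,r/\delta).\]
\end{definition}

We count the exceptional scales as in Cheeger--Naber \cite{CN}.

\begin{lemma}\label{scales}
Let $r_0\le\bar r$ and $0<r_{k+1}\le r_k/2$. For each $z$, there are at most $C(n,K,v,\delta,\bar r)$ indices $k$ such that $z$ is not $\delta$-conical at scale $r_k$.
\end{lemma}

\begin{proof}
Only boundedly many $r_k$ exceed $\delta^2$. For the others, the intervals $[\delta r_k,r_k/\delta]$ lie in $(0,1]$ and overlap at most $C(\delta)$ times. On $(0,1]$, the functions $\vartheta_z(t)$ and $\Theta_z(t,t)$ are nonincreasing, with values in $[v/V(1),1]$. Each exceptional interval lowers the sum of their logarithms by at least $\log(1+\delta)$.
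\end{proof}

From the structure theory of Ricci limit spaces we need only the analytic form of Cheeger--Colding's theorem that almost volume cones are almost metric cones.

\begin{theorem}[\cite{CC}; see also {\cite[Section 6]{CJN}}]\label{cone}
Let $z$ be $\delta$-conical at scale $r$, with $\delta$ small, and rescale the metric $g$ so that $r=1$. Then there is a smooth function $b$ on $B_{16}(z)$ such that
\[\operatorname{tr}\Hess b=n,\qquad|\nabla b|\le C(n,K,v),\qquad\big|b-\tfrac12d(z,\cdot)^2\big|\le\Psi,\]
\[\int_{B_{16}(z)}\Big(|\Hess b-g|^2+\big||\nabla b|^2-2b\big|^2\Big)\le\Psi,\]
where $\Psi=\Psi(\delta;n,K,v)$.
\end{theorem}

\section{Short closed geodesics and heights of loops}

We first bound the heights when there is no short closed geodesic. Tracking a free homotopy by short based loops is an idea from the quantitative Morse theory of Nabutovsky--Rotman \cite{NR03,NR13}. The new ingredient is Proposition \ref{drop}.

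\begin{proposition}\label{height}
If $\ell(M)>4$, then every loop $\gamma$ with $|\gamma|\le4$ is null-homotopic, and
\[\hgt(\gamma)\le C(n,K)\log(2+1/\vol M).\]
\end{proposition}

\begin{proof}
Let $x$ be the base point of $\gamma$.

\begin{claim}\label{nogap}
If $12\le t<\hgt(\gamma)$, then some loop at $x$ of length at most $6$ has its height in $(t,t+5]$.
\end{claim}

Parametrize $\gamma$ with constant speed. The Birkhoff deformation and (3) of Lemma \ref{elem} give $4$-Lipschitz free loops $\gamma=\gamma^0,\gamma^1,\dots,\gamma^N$, where $\gamma^N$ is constant and consecutive loops are uniformly $\epsilon$-close. Here $\epsilon<1/4$ is less than the injectivity radius. Let $\sigma_i$ be a minimal geodesic from $x$ to $\gamma^i(0)$, and put $\hat\gamma^i:=\sigma_i\gamma^i\bar\sigma_i$. Then $|\hat\gamma^i|\le6$, $\hat\gamma^0=\gamma$ and $\hgt(\hat\gamma^N)\le2$.

Let $\tau$ be the minimal geodesic from $\gamma^i(0)$ to $\gamma^{i+1}(0)$, and put $\eta:=\sigma_i\tau\bar\sigma_{i+1}$, so that $|\eta|<5/2$. By (2) of Lemma \ref{elem},
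\[\hat\gamma^i\sim_7\sigma_i\tau\gamma^{i+1}\bar\tau\bar\sigma_i\sim_{12}\eta\hat\gamma^{i+1}\bar\eta.\]
Thus $\hgt(\hat\gamma^i)\le\max\{12,\hgt(\hat\gamma^{i+1})+5\}$. The claim follows by taking the largest $i$ with $\hgt(\hat\gamma^i)>t$.

Now put $k:=\lceil2V(7)/V(1)\rceil$ and $B:=5k+10$. Let $S\ge4$ satisfy $S+B\le\hgt(\gamma)$. By Claim \ref{nogap}, each of the $k$ intervals $(S+3+5j,S+8+5j]$, $1\le j\le k$, contains the height of a loop at $x$ of length at most $6$. Proposition \ref{drop}, with $R=1$ and $r=6$, gives
\[\Theta_x(S+B,1)\le\tfrac12\Theta_x(S,1).\]
On the other hand, $\vol M/V(1)\le\Theta_x(S,1)\le1$ for every $S$. Consequently
\[\hgt(\gamma)\le4+B\Big(1+\log_2\frac{V(1)}{\vol M}\Big).\qedhere\]
\end{proof}

We next pass from single loops to families. Statements of this type are due to Gromov \cite{G78} and, with explicit constants, to Nabutovsky--Rotman \cite{NR13}. We include a short proof, which uses the shifted grids of Kolmogorov and Ostrand \cite{Os}. Let $\Omega_x$ be the space of continuous loops at $x$.

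\begin{proposition}\label{fam}
Let $H\ge4$, and assume that every loop of length at most $4$ is null-homotopic with height less than $H$. Then every continuous map $f:\mathbf S^m\to\Omega_x$ is homotopic to a family of loops of length at most $4(m+1)H$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a path with $|\alpha|\le3$, and let $\sigma$ be a minimal geodesic with the same endpoints. Then
\begin{equation}\label{straight}
\alpha\sim_{H+1}\alpha\bar\sigma\sigma\sim_{H+1}\sigma.
\end{equation}

After approximation by broken geodesics, all loops $f(z)$ are $L$-Lipschitz for some $L>0$. Put $N:=\lceil L/3\rceil$ and divide $[0,1]$ into $N$ equal intervals. This writes $f(z)=\alpha_1(z)\cdots\alpha_N(z)$ with $3$-Lipschitz paths $\alpha_j(z)$. Fix $\epsilon\le1/4$ less than the injectivity radius. Choose $\eta>0$ such that $f(z)$ and $f(z')$ are uniformly $\epsilon$-close whenever $z,z'\in\mathbf S^m\subset\mathbf R^{m+1}$ lie in a cube of side $\eta$.

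For $1\le j\le N$, let the $j$-th grid be the union of the hyperplanes on which some coordinate belongs to $\eta(\mathbf Z+j/N)$. Let $\chi_j:\mathbf R^{m+1}\to[0,1]$ be continuous, equal to $0$ on this grid, and equal to $1$ at distance at least $\eta/(3N)$ from it. Each coordinate of a point is that close to at most one grid. Hence at each $z$ we have $\chi_j(z)=1$ for all but at most $m+1$ indices $j$.

For each closed cube $Q$ of the $j$-th grid which meets $\mathbf S^m$, choose $z_Q\in Q\cap\mathbf S^m$. For $z\in Q\cap\mathbf S^m$, first apply (2) of Lemma \ref{elem} to $\alpha_j(z)$ and $\alpha_j(z_Q)$, and then apply \eqref{straight} to $\alpha_j(z_Q)$. We obtain paths $\alpha_j(z,s)$, $0\le s\le1$, continuous in $(z,s)$ and with endpoints independent of $s$, such that
\[\alpha_j(z,0)=\alpha_j(z),\qquad|\alpha_j(z,s)|\le H+2,\qquad|\alpha_j(z,1)|\le3/2.\]
Replace each $\alpha_j(z)$ by $\alpha_j(z,\chi_j(z))$. The new family is continuous because $\chi_j$ vanishes on the boundaries of the cubes, and it is homotopic to $f$. Its lengths are at most
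\[\tfrac32N+(m+1)(H+2)\le\tfrac12L+\tfrac32+(m+1)(H+2).\]
Apply (3) of Lemma \ref{elem} and repeat. After finitely many rounds, the lengths are at most $2(m+1)(H+2)+4\le4(m+1)H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\ell(M)>4$. By Proposition \ref{height}, the hypothesis of Proposition \ref{fam} holds with $H=C(n,K)\log(2+1/\vol M)$. Since $\pi_1(M)$ is generated by loops of length at most $3$, the manifold $M$ is simply connected. By the Hurewicz theorem, $\pi_m(\Omega_x)=\pi_{m+1}(M)\ne0$ for some $1\le m\le n-1$. Proposition \ref{fam} gives an essential map $f:\mathbf S^m\to\Omega_x$ whose loops have length at most $4nH$.

Suppose that $\ell(M)>4nH$. Then $f$ is homotopic in the free loop space $\Lambda M$ to a family of constant loops, that is, to a map $\mathbf S^m\to M$. Evaluating the homotopy at the base point shows that this map is null-homotopic. So $f$ is null-homotopic in $\Lambda M$. But $\pi_m(\Omega_x)\to\pi_m(\Lambda M)$ is injective, because the fibration $\Lambda M\to M$ has a section. This contradiction proves $\ell(M)\le4nH$.
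\end{proof}

\begin{remark}
The constant in Theorem \ref{main} is explicit; for $K=0$ one has $B=10\cdot7^n+10$ above. We do not know whether the logarithm can be removed. By \cite[Theorem 1.2]{Ho}, the diameter in front of it may be replaced by $(\lambda_{1,p}(M))^{-1/p}$, uniformly in $p$, or by the inverse of the Cheeger constant.
\end{remark}

\begin{proof}[Proof of (1) of Theorem \ref{fill}]
We refine Gromov's presentation of the fundamental group by short loops \cite{G99}. Let $x$ be the base point of $\gamma$. By Corollary \ref{count}, the loops at $x$ of length at most $3$ lie in at most $V(4)/v$ classes of $\sim_6$. Take these classes as letters, and represent each by a loop of length at most $3$. Every word in the letters and their inverses then defines a loop. Let $G$ be the group generated by the letters, with the following relators: all words of length at most $4$ whose loops are null-homotopic with height at most $24$.

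For each $y$ fix a minimal geodesic $\sigma_y$ from $x$ to $y$. If $\alpha$ is a path from $y$ to $y'$ with $|\alpha|\le1$, let $[\alpha]$ be the letter of $\sigma_y\alpha\bar\sigma_{y'}$. The following words are relators:
\begin{itemize}
\item $[\alpha]$ for constant $\alpha$, and $[\alpha][\bar\alpha]$;
\item $[\alpha][\alpha'][\alpha\alpha']^{-1}$, if $|\alpha\alpha'|\le1$;
\item $[\alpha_1][\alpha_2][\alpha_3][\alpha_4]$, if $\alpha_1\alpha_2\alpha_3\alpha_4$ is a loop of height at most $1$.
\end{itemize}
Indeed, replace each representative by the corresponding loop $\sigma_y\alpha\bar\sigma_{y'}$, which keeps the length below $24$, and cancel the paths $\bar\sigma_y\sigma_y$.

Divide $\gamma$ into $q=\lceil L\rceil$ arcs $\alpha_k$ of length at most $1$, and put $w(\gamma):=[\alpha_1]\cdots[\alpha_q]$. Then $\gamma$ is $\sim_{6q}$-equivalent to the loop of this word. Cut a Lipschitz homotopy into small squares. The relators above show that the element $w(\gamma)\in G$ depends only on the homotopy class of $\gamma$. So it is trivial.

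Up to renaming letters, the pair consisting of the presentation and the word $w(\gamma)$ ranges over a finite set which depends only on $n,K,v,L$. For each pair in this set in which the word is trivial, fix one reduction to the empty word by inserting and deleting relators and cancelling pairs. All words occurring in these finitely many reductions have length at most some $Q(n,K,v,L)$. Each move is realized in $M$ by a homotopy through loops of length less than $3Q+25$. Hence $\hgt(\gamma)\le\max\{6q,3Q+25\}$.
\end{proof}

This argument does not give a computable constant. Combining it with Proposition \ref{fam}, we obtain:

\begin{corollary}\label{families}
Assume \eqref{ric} and $v(M)\ge v$, and let $M$ be simply connected. Then every map $\mathbf S^m\to\Omega_x$ is homotopic to a family of loops of length at most $C(n,K,v)(m+1)\diam M$.
\end{corollary}

\section{Isoperimetric inequality for loops}

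Throughout this section $\vol M\ge v$. Put
\[a(x,r):=r^{-2}\sup\{A(\gamma):\gamma\text{ is a loop at $x$ with }\hgt(\gamma)<r\}.\]
For a fixed $M$, coning off in normal coordinates shows that $a(x,r)\le1$ for all $x$ and all sufficiently small $r$. Our task is to bound $a$ independently of $M$. The first lemma loses a constant, but applies at every scale.

\begin{lemma}\label{anyscale}
If $r\le\bar r$, then
\[a(x,r)\le C_0\sup_{y\in B_r(x)}a(y,r/100),\qquad C_0=C_0(n,K,v,\bar r)\ge1.\]
In particular, $a$ is bounded on $M\times(0,\bar r]$ for each fixed $M$.
\end{lemma}

\begin{proof}
Put $q:=2000$ and $\rho:=r/q$. Choose a $\rho$-dense subset of $B_r(x)$ of bounded cardinality. For each $y\in B_r(x)$, fix a geodesic $\sigma_y$ of length at most $\rho$ from a point of this subset to $y$.

Divide an $r$-Lipschitz loop $\beta$ at $x$ into $q$ arcs $\beta_k$ over equal intervals, with endpoints $y_{k-1},y_k$. The \textit{type} of $\beta$ is the list of the $\sim_{6\rho}$-classes of the paths $\sigma_{y_{k-1}}\beta_k\bar\sigma_{y_k}$. Corollary \ref{count}, with $R=3\rho$, and the Bishop--Gromov inequality bound the number of types by some $N(n,K,v,\bar r)$.

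Two loops of the same type are joined by an $8\rho$-ladder, whose rungs $\tau_k$ pass through the common points of the dense subset. By (2) of Lemma \ref{elem}, two sufficiently close $r$-Lipschitz loops are also joined by an $8\rho$-ladder. In both cases there are $q$ cells, based in $B_r(x)$ and of height less than $16\rho<r/100$.

Let $\hgt(\gamma)<r$. By (3) of Lemma \ref{elem}, there is a finite chain of $r$-Lipschitz loops at $x$ from $\gamma$ to the constant loop, with consecutive members as close as we wish. Starting at $\gamma$, jump to the last member of the same type, step to the next member, and repeat. We arrive after at most $2N$ moves. Lemma \ref{ladder} now gives the assertion.
\end{proof}

At a conical scale we gain a factor instead. The use of maximal functions along a flow follows Crippa--De Lellis \cite{CD} and Kapovitch--Wilking \cite{KW}. Here we must also keep track of homotopies.

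\begin{lemma}\label{conical}
There are $\delta>0$ and $C_1\ge1$, depending only on $n,K,v$, with the following property. If a point $z$ with $d(x,z)\le3r$ is $\delta$-conical at scale $r$, then
\[a(x,r)\le C_1+\tfrac12a^*,\qquad a^*:=\sup\{a(y,\rho):y\in B_{20r}(x),\ 0<\rho\le r/100\}.\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and put $\theta:=1/(100(8n+3))$. We shall choose $T\ge1$ large, then $\tau,\epsilon\in(0,1)$ small with $1/\tau\in\mathbf N$, and finally $\delta$ small. The constants $C,c$ depend only on $n,K,v$. Balls of radius $\rho\le1$ have volume at least $c\rho^n$, and $J\le2$ on stable geodesics of length at most $1$.

\medskip\noindent\textit{Step 1: the flow and its good points.}
Take $b$ from Theorem \ref{cone}, and let $\Phi_t$ be the flow of $-\nabla b$. Since $b$ decreases along the flow, trajectories starting in $B_8(z)$ stay in $B_9(z)$. The Jacobian of $\Phi_t$ is $e^{-nt}$. Using a cutoff, choose a continuous $f\ge0$ on $M$ with $\int f^2\le\Psi$ and
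\[f\ge|\Hess b-g|+\big||\nabla b|^2-2b\big|\quad\text{on }B_{12}(z).\]
Let $G(p)$ be the mean, over the unit vectors $\xi\in T_pM$, of
\[\sup_{R>0}\frac1R\int_0^Rf(\exp_pt\xi)\,dt.\]
Then $G$ is lower semicontinuous and $G\ge f$. The geodesic flow preserves the Liouville measure, so the maximal ergodic theorem gives $\int G^2\le4\int f^2\le\Psi$.

Call $p\in B_8(z)$ \textit{good} if $\int_0^TG(\Phi_tp)\,dt\le\epsilon$. The set $E$ of the remaining points of $B_8(z)$ is open, and
\[\vol E\le\epsilon^{-1}Te^{nT}\int_{B_9(z)}G\le\Psi.\]

For a Borel function $\phi\ge0$ and $R\le1$, let $F^\phi_R(p,q)$ be the sum of $\int_\gamma\phi$ over all stable geodesics $\gamma$ from $p$ to $q$ of length at most $R$. We put $F^\phi_R(p,q):=\infty$ if $q$ is a critical value of $\exp_p$, which happens only for a null set of $q$. The area formula gives
\[\int_MF^\phi_R(p,q)\,dq\le2\int_{\{|w|\le R\}}\int_{\gamma_w}\phi\;dw.\]
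By the definition of $G$, and by the invariance of the Liouville measure, respectively,
\begin{equation}\label{F}
\int_MF^f_R(p,q)\,dq\le CR^{n+1}G(p),\qquad
\iint_{M\times M}F^\phi_R\le CR^{n+1}\int_M\phi.
\end{equation}

\medskip\noindent\textit{Step 2: transporting a short path.}

\begin{claim}\label{strip}
Let $p,q\in B_4(z)$ be good, and let $\alpha$ be a path from $p$ to $q$ with $|\alpha|\le\rho\le1/4$. Let $0=t_0<\dots<t_N=T$ have steps at most $\rho$. Then there are paths $\alpha^k$ from $\Phi_{t_k}p$ to $\Phi_{t_k}q$, with $\alpha^0=\alpha$ and $|\alpha^k|<8\rho$, such that
\[\alpha^k\sim_{C\rho}\pi_k\,\alpha^{k+1}\,\bar\pi'_k.\]
Here $\pi_k$ and $\pi_k'$ are the trajectories of $p$ and $q$ over $[t_k,t_{k+1}]$.
\end{claim}

To see this, put
\[I_p(y):=\int_0^TF^f_{4\rho}(\Phi_tp,\Phi_ty)\,dt,\]
and define $I_q$ in the same way. By \eqref{F}, the integral of $I_p+I_q$ over $B_8(z)$ is at most $Ce^{nT}\epsilon\rho^{n+1}$. If $\epsilon$ is small in terms of $T$, we can therefore fix $y\in B_\rho(p)$ with $I_p(y)+I_q(y)\le\rho$.

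Let $\beta$ be a path from $p$ to $y$ with $|\beta|\le2\rho$. Call a homotopy $\{\beta_u\}$ starting at $\beta$ \textit{admissible} if $\sup_u|\beta_u|<4\rho$ and $\beta_u$ joins $\Phi_{t(u)}p$ to $\Phi_{t(u)}y$, where $t(u)$ is continuous and nondecreasing with $t(0)=0$. Let $\lambda(t)$ be the infimum of the lengths of the paths which can be reached in this way at time $t$.

When such paths exist, they form a union of $\sim_{4\rho}$-classes. So $\lambda(t)$ is attained by a stable geodesic $\gamma$. Pushing $\gamma$ by the flow shows that the upper right derivative of $\lambda$ satisfies
\[D^+\lambda(t)\le-\int_\gamma\Hess b(\dot\gamma,\dot\gamma)\le F^f_{4\rho}(\Phi_tp,\Phi_ty),\]
where $\gamma$ has unit speed. Attaching arcs of the two trajectories to $\gamma$ shows that $\lambda(t+s)\le\lambda(t)+Cs$ as long as the right side is less than $4\rho$.

Thus $\lambda(t)-Ct$ is nonincreasing on every interval $[0,t']$ on which $\lambda<4\rho$. A nonincreasing function falls by at least the integral of its derivative, so on such an interval
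\[\lambda\le2\rho+I_p(y)\le3\rho.\]
The bound $\lambda(t+s)\le\lambda(t)+Cs$ then extends the interval by a definite amount. Hence an admissible homotopy reaches the time $T$. The same holds with $q$ in place of $p$.

Apply this to a minimal geodesic $\beta$ from $p$ to $y$, and to the path $\beta':=\bar\alpha\beta$ from $q$ to $y$. Choose members $\beta^k,\beta'^k$ of the two homotopies at time $t_k$, and put $\alpha^k:=\beta^k\overline{\beta'^k}$ for $k\ge1$. Note that $\alpha\sim_{8\rho}\beta\overline{\beta'}$. Attach the trajectories, of length at most $C\rho$, to the homotopies between consecutive times, and cancel the trajectory of $y$. This proves Claim \ref{strip}.

\medskip\noindent\textit{Step 3: moving the loop to a good position.}
Let $\gamma$ be a loop at $x$ with $\hgt(\gamma)<1$. Divide it into $1/\tau$ arcs $\gamma_k$ of length at most $\tau$, with endpoints $x_{k-1},x_k$, the indices being cyclic. Choose points $p_k\in B_\tau(x_k)$ independently and uniformly. The probability that some $p_k$ lies in $E$ is at most $\Psi$. By \eqref{F}, the expectation of $\sum_kF^{1_E}_{3\tau}(p_{k-1},p_k)$ is at most $\Psi$. So we can fix good points $p_k$ for which this sum is at most $\tau$.

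Let $\sigma_k$ be a minimal geodesic from $x_k$ to $p_k$, and let $\beta_k$ be a shortest path in the $\sim_{4\tau}$-class of $\bar\sigma_{k-1}\gamma_k\sigma_k$. It is a stable geodesic of length at most $3\tau$. Their concatenation $\beta$ is a loop at $p_0$ contained in $B_4(z)$. We have $|\beta|\le3$, and the part of $\beta$ in $E$ has length at most $\tau$. The $\sigma_k$ form a $6\tau$-ladder from $\gamma$ to $\beta$, so Lemma \ref{ladder} gives
\begin{equation}\label{s3}
A(\gamma)\le A(\beta)+144\tau a^*,\qquad\hgt(\beta)\le C.
\end{equation}

\medskip\noindent\textit{Step 4: contracting the loop.}
The parameters $u$ with $\int_0^Tf(\Phi_t\beta(u))\,dt\ge1$ form a compact subset of the open set $\beta^{-1}(E)$. So they are covered by finitely many of its components. These components give arcs of $\beta$ with good endpoints and with lengths $\rho_j>0$, where $\sum\rho_j\le\tau$.

Push the rest of $\beta$ by $\Phi_t$, $0\le t\le T$. There the flow stretches tangent vectors by a factor at most $e^{1-t}$. So the swept area is at most $C$, and the final length is at most $3e^{1-T}$.

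Transport the $j$-th exceptional arc by Claim \ref{strip}, using at most $2T/\rho_j$ steps. Each step produces a cell of height less than $C\rho_j\le1/100$, based in $B_9(z)\subset B_{20}(x)$. The filling areas of all these cells add up to at most $CT\sum\rho_j\,a^*\le CT\tau a^*$.

The final paths form a loop $\beta^T$ at $\Phi_Tp_0$. The trajectories of the subdivision points form a $CT$-ladder from $\beta$ to $\beta^T$. Therefore
\begin{equation}\label{s4}
A(\beta)\le A(\beta^T)+C+CT\tau a^*,\qquad
|\beta^T|\le3e^{1-T}+8\tau,\qquad\hgt(\beta^T)\le CT.
\end{equation}

Along the trajectory of $p_0$ we have $\frac d{dt}b=-|\nabla b|^2\le-2b+f$. Since $p_0$ is good, this gives
\[d(z,\Phi_Tp_0)^2\le Ce^{-2T}+2\epsilon+\Psi.\]
Conjugate $\beta^T$ by a minimal geodesic from $z$, and call the resulting loop $\beta^*$. If $T$ is large and $\tau,\epsilon,\delta$ are small, then
\[|\beta^*|\le\theta,\qquad\hgt(\beta^*)\le CT,\qquad A(\beta^*)=A(\beta^T).\]

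\medskip\noindent\textit{Step 5: the remaining loop has small height.}
Put $R:=4n\theta$. For small $\delta$, the rescaled model volumes satisfy $V(R+\theta)/V(R)\le4/3$. Suppose that $\hgt(\beta^*)>(8n+2)\theta$. Apply Proposition \ref{drop} to the constant loop and $\beta^*$, with $S=r=\theta$ and $S'=CT+R+1$. If $\delta\le\min\{\theta,1/S'\}$, monotonicity gives
\[\Theta_z(1/\delta,1/\delta)\le\Theta_z(S',R)\le\tfrac23\Theta_z(\theta,R)\le\tfrac23\Theta_z(\delta,\delta).\]
This is impossible, since $z$ is $\delta$-conical. Hence $\hgt(\beta^*)<1/100$, and $A(\beta^*)\le10^{-4}a^*$. Together with \eqref{s3} and \eqref{s4}, this yields
\[A(\gamma)\le C+(144\tau+CT\tau+10^{-4})\,a^*.\]
For small $\tau$, the coefficient of $a^*$ is at most $1/2$.
\end{proof}

\begin{proof}[Proof of (2) of Theorem \ref{fill}]
By (1), it suffices to prove $a(x_0,r_0)\le C(n,K,v,\bar r)$ for all $x_0$ and all $r_0\le\bar r$. Take $\delta$ from Lemma \ref{conical}. Call a pair $(x,r)$ \textit{regular} if some point within distance $3r$ of $x$ is $\delta$-conical at scale $r$.

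We define pairs $(x_k,r_k)$ inductively, and write $a_k:=a(x_k,r_k)$. If $(x_k,r_k)$ is regular, we use Lemma \ref{conical}; otherwise we use Lemma \ref{anyscale}. In either case we choose $(x_{k+1},r_{k+1})$ so that $a_{k+1}$ is at least $2/3$ of the supremum in that lemma. Then $r_{k+1}\le r_k/100$, and
\[
\begin{array}{lll}
a_k\le C_1+\frac34a_{k+1},&d(x_k,x_{k+1})\le20r_k&\text{if $(x_k,r_k)$ is regular},\\[3pt]
a_k\le\frac32C_0\,a_{k+1},&d(x_k,x_{k+1})\le r_k&\text{otherwise}.
\end{array}
\]
The points $x_k$ converge to a point $x_\infty$. If $(x_k,r_k)$ is not regular, then
\[d(x_k,x_\infty)\le r_k+20\sum_{j>k}r_j\le3r_k,\]
so $x_\infty$ is not $\delta$-conical at scale $r_k$. By Lemma \ref{scales}, this happens for at most $N=N(n,K,v,\bar r)$ indices.

Put $u_k:=\max\{a_k,4C_1\}$. At regular indices $u_k\le u_{k+1}$, and at the others $u_k\le\frac32C_0u_{k+1}$. Since $a_k\le1$ for all large $k$, we conclude that
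\[a_0\le4C_1\big(\tfrac32C_0\big)^N.\qedhere\]
\end{proof}

The last application is a homological form of Theorem \ref{fill}.

\begin{corollary}\label{homology}
Assume \eqref{ric} and $v(M)\ge v$. Then every loop $\gamma$ which is trivial in $H_1(M;\mathbf Z)$ bounds an integral Lipschitz $2$-chain of area at most
\[C(n,K,v)\,(|\gamma|+\diam M)\diam M.\]
\end{corollary}

\begin{proof}
Let $\diam M=1$. We use the presentation from the proof of (1) of Theorem \ref{fill}. Divide $\gamma$ into $q\le|\gamma|+1$ arcs of length at most $1$. As a $1$-cycle, $\gamma$ differs from the loop of the word $w(\gamma)$ by $q$ loops of height less than $12$.

The loop $\gamma$ is homotopic to a product of commutators, so $w(\gamma)$ is trivial in the abelianization of $G$. Only finitely many integer matrices of relators occur, and each has a linear right inverse on its image lattice. Hence the abelianized word is an integer combination of relators, with coefficients whose absolute values sum to at most $Cq$.

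Every relator has height at most $24$. By (2) of Theorem \ref{fill}, each of these at most $Cq$ loops bounds a disc of area at most $C$.
\end{proof}

\end{document}
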